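\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Inverse modified scattering for the Vlasov--Poisson system\\ with finite energy and entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the inverse modified scattering problem for the electrostatic Vlasov--Poisson system for every scattering profile with finite mass, energy, entropy and logarithmic spatial moment. No smallness, boundedness or regularity is assumed. For bounded, polynomially decaying profiles, the solution is unique in a class of weak solutions on whose spatial density no bound is imposed. We also show that every classical solution with compactly supported Cauchy data, of any size, has a scattering profile locally in $L^1$. This profile carries all of the mass exactly when the limiting distribution of momenta is absolutely continuous.
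\end{abstract}

\tableofcontents

\section{Introduction}

A collisionless gas of like charges in $\R^3$, with phase space density $f(t,x,p)\geq 0$, is governed by the Vlasov--Poisson system
\begin{equation}\label{VP1}
\partial_t f+p\cdot\nabla_x f+\nabla\phi\cdot\nabla_p f=0,
\end{equation}
\begin{equation}\label{VP2}
\nabla\phi=K*\varrho,\qquad \varrho(t,x)=\int_{\R^3}f(t,x,p)\,dp,\qquad K(x)=\frac{x}{4\pi|x|^3}.
\end{equation}
Given a non-negative $f_\infty\in L^1(\R^6)$, set
\begin{equation}\label{rhoinf}
\varrho_\infty(p)=\int_{\R^3}f_\infty(x,p)\,dx,\qquad \nabla\phi_\infty=K*\varrho_\infty .
\end{equation}
A solution $f$ is said to \emph{scatter to $f_\infty$} if
\begin{equation}\label{scatter}
f\big(t,x+tp-\log t\,\nabla\phi_\infty(p),p\big)\longrightarrow f_\infty(x,p)\quad\text{in }L^1(\R^6)\text{ as }t\to\infty .
\end{equation}
The inverse scattering problem asks for such a solution when $f_\infty$ is prescribed. Schlue--Taylor \cite{ST} solve it for smooth compactly supported $f_\infty$. The other known constructions, of Flynn--Ouyang--Pausader--Widmayer \cite{FOPW} and Bigorgne \cite{Big}, require at least two derivatives and polynomial decay. Our first result needs only the physical quantities and one logarithmic moment. Solutions are understood in the Lagrangian sense of Definition \ref{def:sol}, and $\jb{x}=(1+|x|^2)^{1/2}$.

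\begin{theorem}[Inverse modified scattering with finite energy and entropy]\label{thm:1}
Let $f_\infty\colon\R^6\to[0,\infty)$ be measurable, with
\begin{equation}\label{hyp}
\iint\big(1+|p|^2+\log\jb{x}+\log_+f_\infty\big)f_\infty\,dx\,dp<\infty .
\end{equation}
Then there is a finite energy solution of \eqref{VP1}--\eqref{VP2}, defined for all $t\in\R$, which scatters to $f_\infty$ and satisfies
\begin{equation}\label{cook}
\int^\infty\big\|t^2\nabla\phi(t,t\,\cdot)-\nabla\phi_\infty\big\|_{L^1+L^\infty}\,\frac{dt}{t}<\infty .
\end{equation}
\end{theorem}

Under \eqref{hyp} the correction $\nabla\phi_\infty$ need not be continuous, or even locally bounded. Condition \eqref{cook} resembles Cook's criterion in linear scattering theory. It says, in a weak norm, that the part of the force which the logarithmic correction does not account for has a finite total effect.

\begin{remark}[The logarithmic moment is sharp]
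Theorem \ref{thm:1} becomes false if $\log\jb{x}$ is replaced by $(\log\jb{x})^\theta$ with $0<\theta<1$, even for smooth bounded profiles. See Proposition \ref{prop:sharp}.
\end{remark}

The second result gives uniqueness for bounded profiles, again without any derivatives.

\begin{theorem}[Well posedness for bounded profiles]\label{thm:2}
Suppose that $f_\infty\in L^1(\R^6)$ and $0\leq f_\infty\leq A\jb{x}^{-m}$, for some $A>0$ and $m>3$. If $T_0$ is large, exactly one solution on $[T_0,\infty)$ scatters to $f_\infty$ and satisfies \eqref{cook}. It obeys $\|\varrho(t)\|_{L^\infty}\lesssim t^{-3}$ and $\|\nabla\phi(t)\|_{L^\infty}\lesssim t^{-2}$.
\end{theorem}

A competing solution is not assumed to have bounded density, finite energy, or any moments. The third result identifies the classical solutions which scatter. Throughout, \emph{classical} means arising from non-negative Cauchy data in $C^1_c(\R^6)$, with no restriction on size or symmetry.

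\begin{theorem}[Scattering profiles of large solutions]\label{thm:3}
For every classical solution, $\int f(t,x,\cdot)\,dx$ converges weakly, as $t\to\infty$, to a measure $\nu$ without atoms. Moreover $f(t,x+tp-\log t\,(K*\nu)(p),p)$ converges in $L^1_{\rm loc}$ to a function $f_\infty$, and $\int f_\infty\,dx$ is the density of the absolutely continuous part of $\nu$. The solution scatters in the sense of \eqref{scatter} if and only if $\nu$ is absolutely continuous.
\end{theorem}

Among classical solutions, uniqueness then requires neither a rate nor strong convergence.

\begin{corollary}[Uniqueness without a rate]\label{cor}
Let $f_\infty$ be as in Theorem \ref{thm:2}. There is at most one classical solution of mass $\|f_\infty\|_{L^1}$ for which the convergence in \eqref{scatter} holds in the sense of distributions.
\end{corollary}

\subsection{Previous scattering results}

Small solutions of \eqref{VP1}--\eqref{VP2} disperse, by Bardos--Degond \cite{BD}. Their modified scattering is due to Choi--Kwon \cite{CK} and Ionescu--Pausader--Wang--Widmayer \cite{IPWW}. Lagrangian treatments of the forward problem for related systems appear in Hong--Pankavich \cite{HP} and, with no derivatives on the Vlasov data, in Cavanagh \cite{Cav}.

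The inverse problem was first solved in \cite{FOPW}. There $f_\infty=\gamma^2$ is integrable, the functions $\jb{x}^5\gamma$, $\jb{x}\nabla\gamma$, $\jb{x}^2\nabla^2\gamma$ are bounded, and $\nabla\phi_\infty\in W^{3,\infty}$. For smooth data the solution can be described to all orders.

\begin{theorem}[Inverse modified scattering for smooth profiles \cite{ST}]\label{thm:ST}
Every non-negative $f_\infty\in C_c^\infty(\R^6)$ is attained by a smooth solution which has an expansion in the functions $t^{-k}(\log t)^l$, $0\leq l\leq k$, to any finite order. This solution is unique among those which satisfy a support condition and share its expansion up to an order depending on the size of $f_\infty$.
\end{theorem}

By Corollary \ref{cor}, the expansion need not be assumed: any classical solution of the correct mass which converges weakly to such a profile has it.

More recently, Bigorgne \cite{Big} has shown that the wave operators are homeomorphisms between open subsets of weighted spaces $W^{N,r}$, where $3/2<r<\infty$, $N\geq2\lfloor3/r\rfloor+2$, and the weights are at least $\jb{x}^7\jb{p}^7$. Every non-negative profile treated in \cite{FOPW,ST,Big} satisfies the hypotheses of Theorem \ref{thm:2}. For their more regular data, those works obtain convergence in stronger topologies than we do.

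For large Cauchy data, modified scattering is known in and near spherical symmetry \cite{Pan21,Big}, and under the assumption that $\|\nabla\phi(t)\|_{L^\infty}\lesssim t^{-a}$ for some $a>5/3$ \cite{Pan22}. The general case is raised as an open problem in \cite{FOPW,ST}. Theorem \ref{thm:3} reduces its $L^1$ form to excluding a singular continuous part of $\nu$. We do not exclude such a part here.

\subsection{Further remarks on the main results}

\begin{remark}[Signs]
The sign in \eqref{rhoinf} makes $\varrho_\infty$ the limit of $t^3\varrho(t,t\,\cdot)$, as in \cite{FOPW,Big}. The arXiv version of \cite{ST} prints the opposite sign, and Theorem \ref{thm:ST} is quoted with \eqref{rhoinf}. Theorem \ref{thm:2} holds in the gravitational case as well, with $-K$ in place of $K$ and the same proof. Repulsion is used only for the compactness step of Theorem \ref{thm:1} and, through \eqref{virial}, in Theorem \ref{thm:3}.
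\end{remark}

\begin{remark}[Uniqueness for unbounded profiles]
No uniqueness is claimed under \eqref{hyp} alone. This regularity is that of the DiPerna--Lions existence theory for the Cauchy problem \cite{DL}, which does not provide uniqueness either.
\end{remark}

\subsection{Overview of the proof}

As in \cite{ST}, the solution is obtained as a limit of \emph{finite problems}, in which the profile is imposed at a large time $T$. The obstacle met there is an inequality of the form $\mathcal E(t)\leq C\int_t^T\mathcal E(s)s^{-1}ds+\cdots$ with $C$ large. It is overcome in \cite{ST} by approximate solutions of high order, at the cost of many derivatives. We use the following three observations instead.

First, the force is estimated only after averaging over a set of particles on which it acts. If these particles have bounded spatial density, the remaining ones influence the average only through their total mass, however concentrated they may be.

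Second, a particle is discarded at time $t$ only if $x-tp$ has deviated from its predicted value by $t^\kappa$, for a small fixed $\kappa>0$. Smaller deviations move $x/t$ by $O(t^{\kappa-1})$ and hardly affect the field. By Liouville's theorem, the rescaled density of the retained particles grows at most like a small power of $t$.

Third, Chebyshev's inequality bounds the discarded mass with a gain of $t^{-\kappa}$. If $\eta(t)$ denotes the norm in \eqref{cook}, the outcome is
\[
\eta(t)\lesssim\Theta(t^{\kappa/8})+t^{-\kappa/2}\Big(1+\int_t^T\eta(s)\frac{ds}{s}\Big),
\]
where $\Theta(\lambda)$ controls the mass of $f_\infty$ in $\{f_\infty>\lambda\}\cup\{|x|>\lambda\}$. This inequality is linear and is no longer borderline. It closes whenever $\int^\infty\Theta(\lambda)\,d\lambda/\lambda<\infty$, which is the content of the two logarithms in \eqref{hyp}.

For uniqueness, the same truncation is combined with a Lagrangian Osgood argument in the manner of \cite{MP,Loe,Mio}. For Theorem \ref{thm:3}, the identity of Illner--Rein and Perthame \cite{IR,Per} gives $|x-tp|=o(t^{1/2})$ on average, along a sequence of times. This is exactly the smallness needed to run the truncation forwards in time on the absolutely continuous part of $\nu$. Strong convergence of the profile uses the maximal function technique of Crippa--De Lellis \cite{CDL}. The variables $(x/t,x-tp)$ used throughout are those of \cite{FOPW}.

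\subsection{Outline of the paper}

Section \ref{sec:prelim} fixes the notion of solution and collects the quoted results and basic inequalities. Section \ref{sec:precise} restates the theorems quantitatively. The characteristics of a given solution are estimated in Section \ref{sec:char}, and these estimates are closed for the finite problems in Section \ref{sec:finite}. The proofs are completed in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lagrangian and classical solutions}

\begin{definition}[Solutions]\label{def:sol}
A solution on an interval $I$ is a non-negative $f\in C(I;L^1(\R^6))$ such that, for each $T\in I$, there is a measurable map $(X,P)\colon I\times\R^6\to\R^6$ with the following properties.
\begin{itemize}
\item For almost every $z$, the curve $(X,P)(\cdot,z)$ is locally absolutely continuous, equals $z$ at time $T$, and solves $\dot X=P$, $\dot P=\nabla\phi(t,X)$, with $\nabla\phi$ given by \eqref{VP2}.
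\item For each $t\in I$, the map $(X,P)(t,\cdot)$ preserves Lebesgue measure, and $f(t,X(t,z),P(t,z))=f(T,z)$ for almost every $z$.
\end{itemize}
\end{definition}

Two results about the Cauchy problem are quoted.

\begin{theorem}[Classical solutions \cite{Pfa,IR,Per}]\label{thm:classical}
Non-negative data in $C^1_c(\R^6)$, posed at any time, launch a unique $C^1$ solution on $\R$, whose support is compact locally uniformly in time. The energy $\frac12\iint|p|^2f+\frac12\|\nabla\phi\|_{L^2}^2$ is conserved and, for $t>0$,
\begin{equation}\label{virial}
\frac{d}{dt}\Big(\frac{V(t)}{t}+t\|\nabla\phi(t)\|_{L^2}^2\Big)=-\frac{V(t)}{t^2},\qquad V(t)=\iint|x-tp|^2f\,dx\,dp .
\end{equation}
\end{theorem}

\begin{theorem}[{Compactness, Bohun--Bouchut--Crippa \cite[Section 7 and Theorem 8.3]{BBC}}]\label{thm:BBC}
Let $f_n$ be classical solutions with uniformly bounded energy, such that $f_n(t_0)$ converges weakly in $L^1(\R^6)$, and let $t_1>t_0$. Then there is a solution $f$ on $[t_0,t_1]$ such that, along a subsequence and for every $t\in[t_0,t_1]$, $f_n(t)\rightharpoonup f(t)$ weakly in $L^1$ and $\nabla\phi_n(t)\to\nabla\phi(t)$ in $L^1_{\rm loc}$. The flow of the limiting field is unique, and $f$ is also a renormalised solution.
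\end{theorem}

\subsection{Functional inequalities}

The norm of $L^1+L^\infty$ on $\R^3$ is used in the form
\[
\|H\|_*=\sup\Big\{\int|H|\sigma\,dq\ :\ 0\leq\sigma\leq1,\ \int\sigma\,dq\leq1\Big\}.
\]
Let $\omega(r)=r(1+\log(1/r))$ for $0<r\leq1$, with $\omega(0)=0$ and $\omega(r)=1$ for $r\geq1$. This function is concave and non-decreasing, and $\omega(r)\lesssim r^{1/2}$. Since $\int_0^1dr/\omega(r)=\infty$, Osgood's lemma applies: a bounded function $D\geq0$ with $D(t)\leq\int_t^\infty c(s)\omega(D(s))ds$, where $c\geq0$ is integrable, vanishes.

Let $\mu$ be a measure and $G$ a measurable set. A map $a$ into $\R^3$ is said to \emph{have density at most $\Lambda$ on $G$} if $\mu(G\cap a^{-1}(S))\leq\Lambda|S|$ for every Borel set $S$.

\begin{proposition}[Averages of the Coulomb kernel]\label{prop:kernel}
Suppose that $\mu(G)\leq M$ and that $a$ has density at most $\Lambda$ on $G$. Then, with absolute constants, for all $\xi,\xi'\in\R^3$,
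\begin{align}
\int_G|K(a-\xi)|\,d\mu&\lesssim M^{1/3}\Lambda^{2/3},\label{k1}\\
\int_G|K(a-\xi)-K(a-\xi')|\,d\mu&\lesssim(M+\Lambda)\,\omega(|\xi-\xi'|).\label{k2}
\end{align}
If in addition $b$ has density at most $\lambda$ on $G$, and $|a-b|\leq r$ on $G$, then
\begin{align}
\int_G|K(a-\xi)-K(b-\xi)|\,d\mu&\lesssim(M+\Lambda+\lambda)\,r^{1/2},\label{k3}\\
\int_G|K(a-\xi)|\,d\mu&\lesssim M+\lambda+r\lambda^{1/3}\Lambda^{2/3}.\label{k4}
\end{align}
\end{proposition}

\begin{proof}
Splitting at $|a-\xi|=R$ bounds the integral in \eqref{k1} by a multiple of $\Lambda R+MR^{-2}$. Take $R=(M/\Lambda)^{1/3}$.

For \eqref{k2}, put $d=|\xi-\xi'|$. If $d\geq1/2$, use \eqref{k1}. Otherwise the set $\{|a-\xi|\leq2d\}$ contributes $O(\Lambda d)$. On its complement the integrand is $O(d|a-\xi|^{-3})$, which contributes $O(\Lambda d\log(1/d)+Md)$.

For \eqref{k3}, note that $|K(u)-K(w)|\lesssim|u-w|^{1/2}(|u|^{-5/2}+|w|^{-5/2})$. This is immediate if $|u-w|\geq\frac12\min(|u|,|w|)$, and follows from the mean value theorem otherwise. Splitting at distance $1$ gives $\int_G|a-\xi|^{-5/2}d\mu\lesssim\Lambda+M$, and likewise for $b$.

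For \eqref{k4}, one has $|a-\xi|\geq\frac12|b-\xi|$ where $|b-\xi|\geq2r$, and there \eqref{k1} is applied to $b$. The rest of $G$ has measure $O(\lambda r^3)$, and there \eqref{k1} is applied to $a$.
\end{proof}

These bounds are uniform in $\xi$, so they may be integrated against any finite measure. In particular, under the hypotheses of \eqref{k3}, for any function $H$ and any finite measure $\nu\geq0$,
\begin{equation}\label{avg}
\int_G|H(b)|\,d\mu\leq(M+\lambda)\|H\|_*,\qquad
\int_G|(K*\nu)(a)-(K*\nu)(b)|\,d\mu\lesssim(M+\Lambda+\lambda)\,r^{1/2}\,\nu(\R^3).
\end{equation}
The first of these is just the definition of $\|\cdot\|_*$. Similarly, if $\nu$ and $\nu'$ are the images of a finite measure $\mu$ under arbitrary maps $c$ and $c'$, then \eqref{k1} and \eqref{k2} give
\begin{equation}\label{coupling}
\|K*\nu\|_*\lesssim\nu(\R^3),\qquad\|K*\nu-K*\nu'\|_*\lesssim\int\omega(|c-c'|)\,d\mu .
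\end{equation}
They also show that $K*\sigma$ is bounded, with modulus of continuity $C\omega$, when $\sigma\in L^1\cap L^\infty$.

\begin{proposition}[Rearrangements close to the identity]\label{prop:rearr}
Let $Z\colon\R^6\to\R^6$ preserve Lebesgue measure, let $0\leq h\in L^1$, and suppose $g\circ Z=h$. If $\int\min(1,|Z(z)-z|)h\,dz\leq\varepsilon$, with $0<\varepsilon\leq1$, then for every $\psi\in C^1_c(\R^6)$,
\[
\|g-h\|_{L^1}\leq4\|h-\psi\|_{L^1}+C_\psi\,\varepsilon^{1/2}.
\]
\end{proposition}

\begin{proof}
One has $\|g-h\|_{L^1}=\|h-h\circ Z\|_{L^1}=2\int(h-h\circ Z)_+dz$. On $\{|Z-z|>\varepsilon^{1/2}\}$ the integrand is at most $h$, and its integral is at most $\varepsilon^{1/2}$. The integral over the complement is at most $2\|h-\psi\|_{L^1}+2\varepsilon^{1/2}\|\nabla\psi\|_{L^\infty}|\operatorname{supp}\psi|$.
\end{proof}

\subsection{Self-similar variables}

For a solution $f$, a characteristic $(X,P)$, and $t\geq1$, define
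\[
Q=\frac Xt,\qquad W=X-tP,\qquad\bar\varrho(t,q)=t^3\varrho(t,tq),\qquad E(t,q)=t^2\nabla\phi(t,tq).
\]
Then $E=K*\bar\varrho$, the measure $\bar\varrho(t)\,dq$ is the mass distribution of $Q(t)$, and
\begin{equation}\label{ode}
\dot Q=-\frac{W}{t^2},\qquad\dot W=-\frac{E(t,Q)}{t},\qquad P=Q-\frac Wt .
\end{equation}
Characteristics will always be labelled by $z\in\R^6$ in such a way that $z\mapsto(X,P)(t,z)$ preserves Lebesgue measure.

\begin{proposition}[Liouville bound]\label{prop:liouville}
Let $\mu=h\,dz$. If $h\leq b(Q(t),W(t))$ on $G$, for some function $b\geq0$, then $Q(t)$ has density at most $\sup_q\int b(q,w)dw$ on $G$. If $h\leq\lambda$ and $|W(t)|\leq R$ on $G$, then $Q(t)$ and $P(t)$ both have density $O(\lambda R^3)$ on $G$.
\end{proposition}

\begin{proof}
The linear maps $(X,P)\mapsto(Q,W)$ and $(X,P)\mapsto(P,W)$ preserve Lebesgue measure. Hence $\mu(G\cap\{Q(t)\in S\})\leq\int_S\int b\,dw\,dq$, and similarly for $P$.
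\end{proof}

\subsection{Constants}

Throughout, $\kappa=1/32$. Implicit constants may depend on an upper bound $M$ for the masses of the solutions and measures involved, and on further parameters where this is stated. They never depend on the times $t$ and $T$.

\section{Precise versions of the main results}\label{sec:precise}

Given a solution $f$ and a field $F=K*\nu$, with $\nu\geq0$ a finite measure, write
\[
g(t,y,p)=f\big(t,y+tp-\log t\,F(p),p\big),\qquad\eta(t)=\|E(t)-F\|_* .
\]
In the first three statements $F=\nabla\phi_\infty$. Thus \eqref{scatter} reads $g(t)\to f_\infty$ in $L^1$, and \eqref{cook} reads $\int^\infty\eta\,dt/t<\infty$. For $\lambda\geq1$ set
\[
\Theta(\lambda)=2\iint_{\{f_\infty>\lambda/2\}}f_\infty+\iint_{\{|x|>\lambda-1\}}f_\infty,\qquad\text{so that}\qquad
\int_1^\infty\Theta\,\frac{d\lambda}{\lambda}=\iint\big(2\log_+(2f_\infty)+\log(1+|x|)\big)f_\infty .
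\]

\begin{theorem}[Existence --- precise statement of Theorem \ref{thm:1}]\label{thm:1p}
If $f_\infty\geq0$ satisfies \eqref{hyp}, there is a solution on $\R$, with energy bounded in time, which scatters to $f_\infty$ and satisfies
\[
\eta(t)\lesssim\beta(t):=\Theta(t^{\kappa/8})+t^{-\kappa/2},\qquad t\geq1 .
\]
The constant depends only on $\|f_\infty\|_{L^1}$ and $\int_1^\infty\Theta\,d\lambda/\lambda$.
\end{theorem}

\begin{proposition}[Necessity of the logarithmic moment]\label{prop:sharp}
Suppose that $0\leq f_\infty\leq A\jb{x}^{-3}$, that $f_\infty$ vanishes for $|p|>1$, and that $\varrho_\infty$ is bounded. If some solution scatters to $f_\infty$ and satisfies \eqref{cook}, then $\iint f_\infty\log\jb{x}<\infty$.
\end{proposition}

For example, take $f_\infty=\jb{x}^{-3}(1+\log\jb{x})^{-2}\chi(p)$, with $\chi\geq0$ a non-zero bump function supported in the unit ball. This profile satisfies \eqref{hyp} with $(\log\jb{x})^\theta$ in place of $\log\jb{x}$, for every $0<\theta<1$, but the conclusion of Theorem \ref{thm:1} fails.

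\begin{theorem}[Bounded profiles --- precise statement of Theorem \ref{thm:2}]\label{thm:2p}
Suppose $\|f_\infty\|_{L^1}\leq M$ and $0\leq f_\infty\leq A\jb{x}^{-m}$ with $m>3$, and put $\delta=\min(\frac18,\frac{m-3}{6})$. There are $T_0\geq1$ and $C$, depending only on $M,A,m$, such that:
\begin{itemize}
\item\textbf{\emph{Existence:}} There is a solution $f$ on $[T_0,\infty)$ which scatters to $f_\infty$ and satisfies
\begin{equation}\label{strong}
f(t,x,p)\leq C\big\langle x-tp+\log t\,F(x/t)\big\rangle^{-m},\qquad\|E(t)-F\|_{L^\infty}\leq t^{-\delta}.
\end{equation}
\item\textbf{\emph{Uniqueness:}} If $T_1\geq T_0$, and $f'$ is a solution on $[T_1,\infty)$ which scatters to $f_\infty$ and satisfies \eqref{cook}, then $f'=f$ on $[T_1,\infty)$.
\end{itemize}
\end{theorem}

\begin{theorem}[Large solutions --- precise statement of Theorem \ref{thm:3}]\label{thm:3p}
Let $f$ be a classical solution.
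\begin{itemize}
\item\textbf{\emph{Limiting momenta:}} The measures $(\int f(t,x,p)dx)\,dp$ converge, against bounded continuous functions, to a measure $\nu$ without atoms. With $F=K*\nu$, one has $\eta(t)\lesssim t^{-1/4}$, with a constant depending on $f$.
\item\textbf{\emph{Limiting profile:}} $g(t)$ converges in $L^1_{\rm loc}(\R^6)$ to some $f_\infty\in L^1\cap L^\infty$.
\item\textbf{\emph{Mass of the profile:}} If $\nu=\sigma\,dp+\nu_s$ is the Lebesgue decomposition, then $\int f_\infty(y,\cdot)dy=\sigma$. The solution scatters to $f_\infty$ if $\nu_s=0$, and scatters to no profile otherwise.
\end{itemize}
\end{theorem}

\section{Estimates for the characteristics}\label{sec:char}

In this section $1\leq t\leq T$, $f$ is any solution on $[t,T]$, and $F=K*\nu$. The masses of $f$ and $\nu$ are at most $M$. The characteristics are \emph{labelled at time $T$}, meaning that $z=(y,p)$ labels the one with
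\[
P(T)=p,\qquad W(T)=y-\log T\,F(p).
\]
Define
\[
U(t)=W(t)+\log t\,F(p)-y,\qquad v(t)=\sup_{t\leq s\leq T}|U(s)|,\qquad Z(t)=\big(W(t)+\log t\,F(P(t)),P(t)\big).
\]
The map $Z(t,\cdot)$ preserves Lebesgue measure, and
\begin{equation}\label{Z}
g(t,Z(t,z))=g(T,z),\qquad Z(t)-z=\big(U(t)+\log t\,(F(P(t))-F(p)),\,P(t)-p\big).
\end{equation}

\begin{proposition}[Pointwise estimates]\label{prop:pointwise}
Let $d(t)=v(t)+(1+\log t)|F(p)|$. For almost every $z$,
\begin{equation}\label{pt}
|W(t)-y|\leq d(t),\qquad\Big|Q(t)-p-\frac yt\Big|\leq\frac{d(t)}{t},\qquad|P(t)-p|\leq\frac{2d(t)}{t},
\end{equation}
and, for every $R>0$,
\begin{equation}\label{stop}
\min(R,v(t))\leq\int_t^T\mathbf 1_{\{v(s)\leq R\}}\,|E(s,Q(s))-F(p)|\,\frac{ds}{s}.
\end{equation}
\end{proposition}

\begin{proof}
The first bound in \eqref{pt} is immediate. By \eqref{ode}, $Q(t)-p=W(T)/T+\int_t^TW(s)s^{-2}ds$. Insert $W=y+U-\log s\,F(p)$, and use
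\[
\frac1T+\int_t^T\frac{ds}{s^2}=\frac1t,\qquad\frac{\log T}{T}+\int_t^T\frac{\log s}{s^2}ds\leq\frac{1+\log t}{t},
\]
to obtain the second. The third follows from $P=Q-W/t$.

Next, $U(T)=0$ and $\dot U=(F(p)-E(s,Q))/s$. The function $v$ is continuous and non-increasing. If $t_*$ is the least $s\in[t,T]$ with $v(s)\leq R$, then $\min(R,v(t))=v(t_*)\leq\int_{t_*}^T|\dot U|\,ds$, which is \eqref{stop}.
\end{proof}

\begin{proposition}[Averaged estimates]\label{prop:track}
Let $\mu=h\,dz$ and $1\leq\lambda\leq t^\kappa$. Let $B$ be a set with $\mu(B)\leq M$, on which $0\leq h\leq\lambda$, $|y|\leq\lambda$ and $|F(p)|\leq t^\kappa$. For $s\in[t,T]$ put $G(s)=B\cap\{v(s)\leq s^\kappa\}$. Then, with constants independent of $\lambda$, the maps $Q(s)$ and $P(s)$ have density $O(s^{7\kappa})$ on $G(s)$, and
\begin{equation}\label{good}
|Q(s)-p|+|P(s)-p|\lesssim s^{2\kappa-1}\ \text{ on }G(s),\qquad\int_{G(s)}|F(P(s))-F(p)|\,d\mu\lesssim s^{-1/4}.
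\end{equation}
Moreover,
\begin{equation}\label{track}
\int_B\min(t^\kappa,v(t))\,d\mu\lesssim t^{-1/4}+\lambda^4\int_t^T\eta(s)\frac{ds}{s}.
\end{equation}
\end{proposition}

\begin{proof}
On $G(s)$ one has $|y|+d(s)\lesssim s^{2\kappa}$. Hence \eqref{pt} gives the first part of \eqref{good}, and also $|W(s)|\lesssim s^{2\kappa}$. The density bounds follow from Proposition \ref{prop:liouville}. The map $z\mapsto p$ has density $O(\lambda^4)$ on $B$, and $\lambda^4\leq s^{7\kappa}$. The second part of \eqref{avg} now yields
\[
\int_{G(s)}\big(|E(s,Q(s))-E(s,p)|+|F(P(s))-F(p)|\big)d\mu\lesssim s^{7\kappa}s^{\kappa-1/2}=s^{-1/4}.
\]
The first part of \eqref{avg} yields $\int_B|E(s,p)-F(p)|\,d\mu\lesssim\lambda^4\eta(s)$. To obtain \eqref{track}, integrate \eqref{stop} over $B$ with $R=t^\kappa$, noting that $B\cap\{v(s)\leq t^\kappa\}\subset G(s)$.
\end{proof}

\section{The finite problems}\label{sec:finite}

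Let $h\in C_c^\infty(\R^6)$ be non-negative with $\|h\|_{L^1}\leq M$, and let $T\geq1$. In this section $F=K*\int h\,dy$, which is smooth, and $f$ is the classical solution with
\begin{equation}\label{final}
f(T,x,p)=h\big(x-Tp+\log T\,F(p),p\big).
\end{equation}
Characteristics are labelled at time $T$, and $\mu=h\,dz$. Then $g(T)=h$ and
\begin{equation}\label{EF}
E(t,q)-F(q)=\int\big(K(q-Q(t))-K(q-p)\big)\,d\mu .
\end{equation}

\subsection{Integrable data}

\begin{proposition}[Uniform estimates for integrable data]\label{prop:L1}
Suppose $\mu(\{h>\lambda\}\cup\{|y|>\lambda\})\leq\Theta(\lambda)$ for all $\lambda\geq1$, where $\Theta$ is non-increasing and $\int_1^\infty\Theta\,d\lambda/\lambda<\infty$. Let $\beta(t)=\Theta(t^{\kappa/8})+t^{-\kappa/2}$. Then, for $1\leq t\leq T$ and $1\leq\lambda\leq t^\kappa$,
\[
\eta(t)\lesssim\beta(t),\qquad\int\min(1,|Z(t)-z|)\,d\mu\lesssim\Theta(\lambda)+\lambda^4\int_t^\infty\beta(s)\frac{ds}{s},
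\]
with constants depending only on $M$ and $\int_1^\infty\Theta\,d\lambda/\lambda$.
\end{proposition}

\begin{proof}
Put $H(t)=\int_t^T\eta\,ds/s$, and apply Proposition \ref{prop:track} with
\[
B=\{h\leq\lambda,\ |y|\leq\lambda,\ |F(p)|\leq t^\kappa\}.
\]
By \eqref{avg} and \eqref{coupling}, the integral of $|F(p)|$ over $\{h\leq\lambda,|y|\leq\lambda\}$ with respect to $\mu$ is $O(\lambda^4)$. Therefore $\mu(B^c)\lesssim\Theta(\lambda)+\lambda^4t^{-\kappa}$. By \eqref{track}, $\mu(B\setminus G(t))\lesssim t^{-\kappa}(1+\lambda^4H(t))$. Altogether,
\begin{equation}\label{lost}
\mu(G(t)^c)\lesssim\Theta(\lambda)+\lambda^4t^{-\kappa}(1+H(t)).
\end{equation}
On the other hand \eqref{EF}, \eqref{coupling} and \eqref{good} give
\[
\eta(t)\lesssim\int\omega(|Q(t)-p|)\,d\mu\lesssim t^{\kappa-1/2}+\mu(G(t)^c).
\]
Choosing $\lambda=t^{\kappa/8}$, one finds for all $t\in[1,T]$ that
\[
-tH'(t)=\eta(t)\lesssim\beta(t)+t^{-\kappa/2}H(t).
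\]
Both $\beta(t)/t$ and $t^{-1-\kappa/2}$ are integrable on $[1,\infty)$, and $H(T)=0$. Gr\"onwall's inequality gives $H\lesssim1$, and hence $\eta\lesssim\beta$.

Now let $\lambda\in[1,t^\kappa]$ be arbitrary. By \eqref{Z},
\[
\int\min(1,|Z(t)-z|)\,d\mu\leq\mu(G(t)^c)+\int_{G(t)}\big(v(t)+\log t\,|F(P(t))-F(p)|+|P(t)-p|\big)d\mu .
\]
By \eqref{lost}, \eqref{good} and \eqref{track}, the right hand side is $O(\Theta(\lambda)+\lambda^4(t^{-\kappa}+H(t)))$. Finally, $t^{-\kappa}+H(t)\lesssim\int_t^\infty\beta\,ds/s$.
\end{proof}

\subsection{Bounded data}

\begin{proposition}[Uniform estimates for bounded data]\label{prop:Linf}
Suppose $h\leq A\jb{y}^{-m}$ with $m>3$, and let $\delta$ be as in Theorem \ref{thm:2p}. There is $T_0\geq1$ such that, for $T_0\leq t\leq T$, the estimates \eqref{strong} hold and $|Z(t)-z|\lesssim t^{-\delta}\jb{y}$. The time $T_0$ and the constants depend only on $M,A,m$.
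\end{proposition}

\begin{proof}
Since $\int h\,dy\lesssim1$, one has $|F|\lesssim1$ and $|F(q)-F(q')|\lesssim|q-q'|^{1/2}$. Let $1\leq t\leq T$ and assume that
\[
\|E(s)-F\|_{L^\infty}\leq s^{-\delta}\quad\text{for all }s\in(t,T].
\]
This assumption is empty if $t=T$. By Proposition \ref{prop:pointwise}, letting $R\to\infty$ in \eqref{stop},
\[
v(t)\lesssim\int_t^T\big(s^{-\delta}+|Q(s)-p|^{1/2}\big)\frac{ds}{s}\lesssim t^{-\delta}+t^{-1/2}\big(\jb{y}+\log t+v(t)\big)^{1/2}.
\]
Young's inequality gives $v(t)\lesssim t^{-\delta}\jb{y}$. By \eqref{pt} and the H\"older bound for $F$, it follows that
\[
|Q(t)-p|+|P(t)-p|\lesssim\frac{\jb{y}+\log t}{t},\qquad|W(t)+\log t\,F(Q(t))-y|+|Z(t)-z|\lesssim t^{-\delta}\jb{y}.
\]
In particular $\jb{W+\log t\,F(Q)}\lesssim\jb{y}$. As $f(t,X,P)=h(z)\leq A\jb{y}^{-m}$, this proves the first part of \eqref{strong} at time $t$.

By Proposition \ref{prop:liouville}, $Q(t)$ therefore has density $O(1)$. On $\{|y|>R\}$, with $R\geq1$, one has $h\lesssim\min(R^{-m},\jb{W+\log t\,F(Q)}^{-m})$, so the density there is $O(R^{3-m})$. The map $z\mapsto p$ obeys the same two bounds. Take $R=t^{1/2}$. In \eqref{EF}, use \eqref{k3} on $\{|y|\leq R\}$, where $|Q(t)-p|\lesssim t^{-1/2}$, and \eqref{k1} on $\{|y|>R\}$. This gives
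\[
\|E(t)-F\|_{L^\infty}\lesssim t^{-1/4}+t^{-(m-3)/3}\lesssim t^{-2\delta}.
\]
If $t\geq T_0$, with $T_0$ large, the left hand side is thus at most $\frac12t^{-\delta}$. It is continuous in $t$, so the assumption propagates from $T$ down to $T_0$.
\end{proof}

\section{The proof of the main results}\label{sec:proof}

\subsection{Existence}

The two existence proofs begin in the same way. Let $h_n$ be the convolution of $f_\infty\mathbf 1_{\{|z|\leq n\}}$ with a non-negative mollifier supported in $\{|z|\leq1/n\}$. Then $h_n\to f_\infty$ in $L^1$ and $\|h_n\|_{L^1}\leq\|f_\infty\|_{L^1}$. Given times $T_n\to\infty$, let $f_n$ solve the finite problem \eqref{final} with data $h_n$ at time $T_n$, and let $F_n$, $g_n$, $Z_n$ be the associated objects. Write $F=\nabla\phi_\infty$ and
\[
f^\sharp(t,x,p)=f_\infty\big(x-tp+\log t\,F(p),p\big).
\]

\begin{proposition}[The profile is attained uniformly]\label{prop:attain}
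If $\lim_{t\to\infty}\limsup_{n\to\infty}\int\min(1,|Z_n(t)-z|)h_n\,dz=0$, then
\begin{equation}\label{attain}
\lim_{t\to\infty}\limsup_{n\to\infty}\|f_n(t)-f^\sharp(t)\|_{L^1}=0 .
\end{equation}
\end{proposition}

\begin{proof}
Define $f_n^\sharp$ like $f^\sharp$, using $h_n$ and $F_n$. Then $\|f_n(t)-f_n^\sharp(t)\|_{L^1}=\|g_n(t)-h_n\|_{L^1}$. By \eqref{Z} and Proposition \ref{prop:rearr}, the iterated upper limit of this quantity is at most $4\|f_\infty-\psi\|_{L^1}$ for every $\psi\in C^1_c$, and so is zero.

It remains to see that $f_n^\sharp(t)\to f^\sharp(t)$ in $L^1$ for fixed $t$. The changes of variables preserve measure, so it suffices to check this with $h_n$ and $f_\infty$ both replaced by some $\psi\in C^1_c$. By \eqref{coupling}, $\|F_n-F\|_*\lesssim\|h_n-f_\infty\|_{L^1}$. Thus $F_n\to F$ in $L^1_{\rm loc}$, which proves the claim for $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1p}]
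By Jensen's inequality,
\[
\int_{\{h_n>\lambda\}}h_n\leq2\int(h_n-\lambda/2)_+\leq2\int(f_\infty-\lambda/2)_+ .
\]
Also $\int_{\{|y|>\lambda\}}h_n\leq\int_{\{|y|>\lambda-1\}}f_\infty$. Proposition \ref{prop:L1} therefore applies to every $h_n$, with the function $\Theta$ of Section \ref{sec:precise}. Letting first $t\to\infty$ and then $\lambda\to\infty$ in its second estimate verifies the hypothesis of Proposition \ref{prop:attain}. So \eqref{attain} holds for any choice of $T_n\to\infty$.

For fixed $n$, the data \eqref{final} have spatial density at most $C_n(1+\log T)^3T^{-3}$, by Proposition \ref{prop:liouville}. Hence $\|\nabla\phi(T)\|_{L^2}\lesssim\|\varrho(T)\|_{L^{6/5}}\to0$ as $T\to\infty$. Choose $T_n\geq n$ so that $\|\nabla\phi_n(T_n)\|_{L^2}\leq1$. The kinetic energy at time $T_n$ is $\frac12\int|p|^2h_n$, so the energies of the $f_n$ are uniformly bounded.

Fix $\tau\in\R$. The functions $f_n(\tau)$ are rearrangements of the $h_n$, and so are equi-integrable. They are also tight. Indeed, given $\varepsilon>0$, \eqref{attain} provides a time $t$ and a ball outside of which $f_n(t)$ has mass less than $\varepsilon$ for all large $n$. The energy bound gives
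\[
\int\big(|X_n(\tau)-X_n(t)|+|P_n(\tau)|\big)h_n\,dz\leq C(1+|t-\tau|),
\]
so $f_n(\tau)$ has mass less than $2\varepsilon$ outside a larger ball. By the Dunford--Pettis theorem, $\{f_n(\tau)\}$ is relatively weakly compact in $L^1$.

Theorem \ref{thm:BBC} on the intervals $[-k,k]$, together with a diagonal argument, now produces a limiting solution $f$ on $\R$. The energy bound and the bound $\eta\lesssim\beta$ pass to the limit by lower semicontinuity. Likewise $\|f(t)-f^\sharp(t)\|_{L^1}\leq\limsup_n\|f_n(t)-f^\sharp(t)\|_{L^1}$, which tends to zero by \eqref{attain}. This is \eqref{scatter}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2p}: existence]
Take $T_n=n$. Since $h_n\leq C_mA\jb{y}^{-m}$, Proposition \ref{prop:Linf} applies uniformly in $n$. The bound $|Z_n(t)-z|\lesssim t^{-\delta}\jb{y}$ and dominated convergence verify the hypothesis of Proposition \ref{prop:attain}, so \eqref{attain} holds.

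By \eqref{strong}, the densities $\varrho_n(t)$ are bounded in $L^1\cap L^\infty$ on $[T_0,T_n]$. The fields $\nabla\phi_n(t)$ are therefore uniformly bounded, with modulus of continuity $C\omega$. By Osgood's estimate, the flows $\Phi_n(t,s,z)$ from time $s$ to time $t$ are locally bounded and equicontinuous in all variables. A subsequence converges locally uniformly to a flow $\Phi$ of measure preserving homeomorphisms.

The functions $f_n(T_0)$ are uniformly bounded. They are tight, by \eqref{attain} and the local boundedness of the flows. Along a further subsequence they converge weakly in $L^1$ to some $f(T_0)$. Then $f_n(t)\rightharpoonup f(t):=f(T_0)\circ\Phi(T_0,t,\cdot)$ for every $t\geq T_0$. Consequently $\varrho_n(t)\rightharpoonup\varrho(t)$ in $L^1$, with a uniform $L^\infty$ bound. Thus $\nabla\phi_n(t)\to\nabla\phi(t)$ pointwise and, by equicontinuity, locally uniformly. It follows that $\Phi$ is the flow of $\nabla\phi$, and $f$ is a solution. Since $F_n\to F$ uniformly by \eqref{k1}, the bounds \eqref{strong} pass to the limit. As in the previous proof, \eqref{attain} implies \eqref{scatter}.
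\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:2p}: uniqueness]
Primes refer to $f'$, and constants may depend on both solutions. Set $e_T=\|f(T)-f'(T)\|_{L^1}$ and $\gamma(t)=\|E(t)-E'(t)\|_*$. By hypothesis, $e_T\to0$ and $\int_{T_1}^\infty\gamma\,dt/t<\infty$.

Fix $T>T_1$. Label the characteristics of both solutions by their position in phase space at time $T$, and let $\mu=h\,dz$ with $h=\min(f(T),f'(T))$. In this proof, put
\[
v(t)=\sup_{t\leq s\leq T}|W(s)-W'(s)|,\qquad G(t)=\{v(t)\leq t^\kappa\},
\]
\[
I(t)=\int_{G(t)}|E(t,Q)-E'(t,Q')|\,d\mu,\qquad D_T(t)=\int_t^TI(s)\frac{ds}{s}.
\]
By \eqref{ode}, $|Q-Q'|(t)\leq v(t)/t$. The proof of \eqref{stop} gives $\int\min(t^\kappa,v(t))\,d\mu\leq D_T(t)$. Hence
\begin{equation}\label{u1}
\mu(G(t)^c)\leq t^{-\kappa}D_T(t),\qquad\int_{G(t)}\omega(|Q-Q'|)\,d\mu\lesssim\omega\big(D_T(t)/t\big),
\end{equation}
where the second bound uses Jensen's inequality.

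By \eqref{strong}, $h\lesssim\jb{W+\log t\,F(Q)}^{-m}$, so $Q(t)$ has density $O(1)$. On $G(t)$, the vectors $W'$ and $W+\log t\,F(Q)$ differ by at most $Ct^\kappa$. There $h\lesssim\jb{(|W'|-Ct^\kappa)_+}^{-m}$, and Proposition \ref{prop:liouville} shows that $Q'(t)$ has density $O(t^{3\kappa})$ on $G(t)$.

\medskip\noindent\textbf{A uniform bound:} Write $|E(Q)-E'(Q')|\leq|E-E'|(Q)+|E'(Q)-E'(Q')|$. Then \eqref{avg}, with $r=t^{\kappa-1}$, gives $I(t)\lesssim\gamma(t)+t^{-1/4}$. Hence
\begin{equation}\label{u2}
D_T(t)\leq b(t):=C\int_t^\infty\big(\gamma(s)+s^{-1/4}\big)\frac{ds}{s}.
\end{equation}
The function $b$ is bounded, is independent of $T$, and tends to zero.

\medskip\noindent\textbf{An Osgood inequality:} Now write $|E(Q)-E'(Q')|\leq|E(Q)-E(Q')|+|E-E'|(Q')$. The first term is $O(\omega(|Q-Q'|))$, because $\bar\varrho$ is bounded. For the second, note that
\[
(E-E')(t,q)=\int\big(K(q-Q(t,\tilde z))-K(q-Q'(t,\tilde z))\big)d\mu(\tilde z)+(K*\pi)(q),
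\]
where the signed measure $\pi$ accounts for $f(T)-h$ and $f'(T)-h$, and has total variation at most $e_T$. By \eqref{k4}, with $a=Q'$ and $b=Q$,
\[
\sup_\xi\int_{G(t)}|K(Q'-\xi)|\,d\mu\lesssim1+t^{\kappa-1}t^{2\kappa}\lesssim1 .
\]
Use this for $\pi$ and for the sources $\tilde z\notin G(t)$, and use \eqref{k2} for the sources $\tilde z\in G(t)$. Together with \eqref{u1}, this gives
\[
I(t)\lesssim t^{3\kappa}\omega\big(D_T(t)/t\big)+t^{-\kappa}D_T(t)+e_T .
\]
For $0\leq D\leq b(T_1)$ one has $D\lesssim\omega(D)$ and $\omega(D/t)\lesssim t^{-1}(1+\log t)\omega(D)$. Thus $I(t)\lesssim t^{-\kappa}\omega(D_T(t))+e_T$. In view of \eqref{u2}, for $T_1\leq t\leq S\leq T$,
\[
D_T(t)\leq b(S)+C\int_t^S\omega(D_T(s))\frac{ds}{s^{1+\kappa}}+Ce_T\log S .
\]
Let $D=\limsup_TD_T$, with $T\to\infty$ through the integers. By Fatou's lemma, followed by the limit $S\to\infty$,
\[
D(t)\leq C\int_t^\infty\omega(D(s))\frac{ds}{s^{1+\kappa}}.
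\]
Osgood's lemma gives $D\equiv0$.

Finally, $|X-X'|+|P-P'|\leq3v$. For every bounded Lipschitz function $\psi$, it follows that $|\int\psi\,(f-f')(t)|\leq C_\psi(D_T(t)+e_T)$. Letting $T\to\infty$ shows that $f(t)=f'(t)$.
\end{proof}

\subsection{Necessity of the logarithmic moment}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Constants may depend on $f$ and $f_\infty$. Note that $F$ is bounded. Let $t$ be large and $T>t$. Label the characteristics at time $T$, as in Section \ref{sec:char}, and let $\mu=\min(g(T),f_\infty)\,dz$. For $L\geq t^2$ put
\[
B_L=\{L<|y|\leq2L,\ |p|\leq1\},\qquad G_L(s)=B_L\cap\{v(s)\leq L/4\}.
\]
On $G_L(s)$, \eqref{pt} gives $|W(s)|+s|Q(s)-p|\lesssim L(1+\log s)$. Since $f_\infty\lesssim L^{-3}$ on $B_L$, the map $Q(s)$ has density $O((1+\log s)^3)$ on $G_L(s)$, and $p$ has density $O(1)$. By \eqref{stop} with $R=L/4$, and by \eqref{avg} and \eqref{cook},
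\[
\frac L4\,\mu(B_L\setminus G_L(t))\lesssim\int_t^T\Big(\eta(s)+L^{1/2}s^{-1/2}(1+\log s)^{7/2}\Big)\frac{ds}{s}\lesssim L^{1/2}.
\]
On $G_L(t)$, \eqref{pt} also gives $|Q(t)|\geq t^{-1}(3L/4-C(1+\log t))-1\geq2$. Sum over $L=2^kt^2$, $k\geq0$, and let $T\to\infty$. Since $g(T)\to f_\infty$ in $L^1$,
\[
\iint_{\{|y|>t^2\}}f_\infty\leq\int_{\{|q|\geq2\}}\bar\varrho(t,q)\,dq+\frac Ct .
\]
Let $0\leq\chi\leq1$ be smooth, equal to $1$ for $|q|\leq1$ and to $0$ for $|q|\geq2$. The functions $\bar\varrho(t)$ and $\varrho_\infty$ have equal mass, so the last integral is at most
\[
\int\chi\,(\varrho_\infty-\bar\varrho(t))\,dq=\int\nabla\chi\cdot(E(t)-F)\,dq\lesssim\eta(t).
\]
Integrating against $dt/t$ shows that $\iint f_\infty\log\jb{y}<\infty$.
\end{proof}

\subsection{Large classical solutions}

\begin{proof}[Proof of Theorem \ref{thm:3p}]
Constants may depend on $f$. The three statements are proved in turn.

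\medskip\noindent\textbf{Limiting momenta:} Label the characteristics by their position at time $1$, and let $\mu=f(1)\,dz$. Then $V=\int|W|^2d\mu$, and \eqref{virial} gives
\begin{equation}\label{disp}
\frac{V(t)}{t}+\|E(t)\|_{L^2}^2+\int_1^\infty\frac{V(s)}{s^2}ds\lesssim1,\qquad t\geq1 .
\end{equation}
Thus $\alpha=(\int_1^\infty|W|^2s^{-2}ds)^{1/2}$ belongs to $L^2(\mu)$. By \eqref{ode} and the Cauchy--Schwarz inequality, $Q(t)$ converges $\mu$-almost everywhere to a limit $p_+$, with
\begin{equation}\label{Qrate}
|Q(t)-p_+|\leq\alpha\,t^{-1/2}.
\end{equation}
Also $P-Q=-W/t\to0$ in $L^2(\mu)$. The distribution of momenta therefore converges to the image $\nu$ of $\mu$ under $p_+$. By \eqref{coupling} and \eqref{Qrate}, $\eta(t)\lesssim t^{-1/4}$. Since $4\pi\|E(t)\|_{L^2}^2=\iint|Q(t,z)-Q(t,\tilde z)|^{-1}d\mu\,d\mu$, Fatou's lemma shows that $\nu$ has finite Coulomb energy, and hence no atoms.

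\medskip\noindent\textbf{Limiting profile:} In the variables $(q,w)=(x/t,x-tp)$, one has $\bar\varrho=\int f\,dw\lesssim\|f\|_{L^\infty}^{2/5}(\int|w|^2f\,dw)^{3/5}$. So \eqref{disp} gives $\|\bar\varrho(s)\|_{L^{5/3}}\lesssim s^{3/5}$. Let $k(s,\cdot)$ be a suitable fixed multiple of the Hardy--Littlewood maximal function of $|\nabla E(s)|$. The standard pointwise inequality for $C^1$ functions (see \cite{CDL}), and the Calder\'on--Zygmund and maximal inequalities, give
\begin{equation}\label{maximal}
|E(s,q)-E(s,q')|\leq|q-q'|\big(k(s,q)+k(s,q')\big),\qquad\|k(s)\|_*\leq\|k(s)\|_{L^{5/3}}\lesssim s^{3/5}.
\end{equation}

Fix $\lambda\geq1$, on which constants may now depend, and let $B=\{|y|+|p|\leq\lambda,\ |F(p)|\leq\lambda\}$. Fix $t$ with $t^\kappa\geq\lambda$, and let $t<T<T'$. In this step, unprimed quantities refer to the labelling at time $T$ from Section \ref{sec:char}, and primed ones to the labelling at time $T'$. Apply Proposition \ref{prop:track}, with $h=1$, on each of $[t,T]$, $[t,T']$ and $[T,T']$. With $G=G(t)\cap G'(t)$, this gives
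\begin{equation}\label{exc}
|B\setminus G|\lesssim t^{-1/4},\qquad\int_B\min(1,v'(T))\,dz\lesssim T^{-1/4}.
\end{equation}
For $s\in[t,T]$ one has $G\subset G(s)\cap G'(s)$, so $Q(s)$ and $Q'(s)$ have density $O(s^{7\kappa})$ on $G$.

Put $N(s)=|W-W'|+s^{9/10}|Q-Q'|$. Since $W'(T)-W(T)=U'(T)$, \eqref{good} gives $N(T)\lesssim v'(T)+T^{2\kappa-1/10}$ on $G$, and $2\kappa<1/10$. The derivative of the weight $s^{9/10}$ has a favourable sign when integrating backwards. Therefore \eqref{ode} and \eqref{maximal} give
\[
N(t)\leq e^JN(T),\qquad J=\int_t^T\Big(s^{-11/10}+s^{-19/10}\big(k(s,Q)+k(s,Q')\big)\Big)ds .
\]
By \eqref{avg} and \eqref{maximal}, $\int_GJ\,dz\lesssim1$ uniformly in $T$ and $T'$, because $-\frac{19}{10}+\frac35+7\kappa<-1$. By \eqref{exc} and Chebyshev's inequality, $\mathbf 1_GN(t)$ then tends to zero in measure as $T,T'\to\infty$.

Now $g(T,z)=f(t,X(t),P(t))$ and $g(T',z)=f(t,X'(t),P'(t))$. As $f(t)$ is bounded and Lipschitz,
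\[
\limsup_{T,T'\to\infty}\int_B|g(T)-g(T')|\,dz\lesssim t^{-1/4}.
\]
Since $t$ may be taken arbitrarily large, $g(T)$ converges in $L^1(B)$. The sets $B$ exhaust $\R^6$ up to a null set, and $g$ is bounded in $L^1\cap L^\infty$. Hence $g(T)$ converges in $L^1_{\rm loc}$ to some $f_\infty\in L^1\cap L^\infty$.

\medskip\noindent\textbf{Mass of the profile:} Return to the labels and the measure $\mu$ of the first step. The functions $g(t)$ and $f(t)$ have the same momentum distribution. Fatou's lemma gives $(\int f_\infty dy)\,dp\leq\nu$, and so $\int f_\infty dy\leq\sigma$.

Choose a Borel set $\Sigma$ with $|\R^3\setminus\Sigma|=0$ and $\nu_s(\Sigma)=0$, and let $\Omega=\{p_+\in\Sigma\}$. Then $\mu(\Omega)=\int\sigma$, and it remains to prove $\|f_\infty\|_{L^1}\geq\mu(\Omega)$. The measure $g(t)\,dz$ is the image of $\mu$ under $Z(t)=(W+\log t\,F(P),P)$, so
\[
\int_{\{|z|\leq R\}}f_\infty\,dz=\lim_{t\to\infty}\mu(\{|Z(t)|\leq R\}).
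\]
It is therefore enough to exhaust $\Omega$, up to a $\mu$-null set, by sets on which $Z(t)$ is bounded in $L^1(\mu)$ uniformly in $t$.

Let $\Omega_\lambda=\Omega\cap\{\sigma(p_+)\leq\lambda,\ \alpha\leq\lambda\}$, with constants again depending on $\lambda$. On this set $p_+$ has density at most $\lambda$, and $|Q(t)-p_+|\leq\lambda t^{-1/2}$. Where $|W(t)|\leq R$, the map $Q(t)$ has density $O(R^3)$. So \eqref{k4} gives, for all $R>0$,
\begin{equation}\label{critical}
\int_{\Omega_\lambda\cap\{|W(t)|\leq R\}}|E(t,Q(t))|\,d\mu\lesssim1+t^{-1/2}R^2 .
\end{equation}
By \eqref{disp} there are times $t_j\to\infty$ with $V(t_j)/t_j\to0$. For $\varepsilon>0$, consider the increasing barrier
\[
R(t)=\varepsilon\,t_j^{1/2}(t/t_j)^\kappa,\qquad t\geq t_j .
\]
Suppose that $|W(t_j)|\leq R(t_j)/2$ and that $|W|$ first meets the barrier at time $t_*$. Then
\[
\frac12\leq\frac{|W(t_*)|-|W(t_j)|}{R(t_*)}\leq\int_{t_j}^\infty\mathbf 1_{\{|W(t)|\leq R(t)\}}\frac{|E(t,Q(t))|}{R(t)}\frac{dt}{t}.
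\]
By Chebyshev's inequality and \eqref{critical}, the labels in $\Omega_\lambda$ with $|W(t)|\geq R(t)$ for some $t\geq t_j$ have measure at most a constant times
\[
\frac{V(t_j)}{\varepsilon^2t_j}+\int_{t_j}^\infty\Big(\frac1{R(t)}+\frac{R(t)}{t^{1/2}}\Big)\frac{dt}{t}\lesssim\frac{V(t_j)}{\varepsilon^2t_j}+\frac{1}{\varepsilon t_j^{1/2}}+\varepsilon .
\]
The constants are independent of $j$ and $\varepsilon$. Letting $j\to\infty$ and then $\varepsilon\to0$ shows that $\sup_{t\geq1}t^{-\kappa}|W(t)|<\infty$ for $\mu$-almost every label in $\Omega_\lambda$.

The sets $\Omega_{\lambda,L}=\Omega_\lambda\cap\{\sup_{t\geq1}t^{-\kappa}|W(t)|\leq L\}$ thus exhaust $\Omega$. On such a set, with constants depending also on $L$, \eqref{ode} gives $|Q-p_+|+|P-p_+|\lesssim t^{\kappa-1}$, and $Q(t)$ and $P(t)$ have density $O(t^{3\kappa})$. By \eqref{avg} and the bound on $\eta$,
\[
\int_{\Omega_{\lambda,L}}\big(|E(t,Q)-F(p_+)|+|F(P)-F(p_+)|\big)d\mu\lesssim t^{-1/4}.
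\]
Since $\frac{d}{dt}(W+\log t\,F(p_+))=(F(p_+)-E(t,Q))/t$, the first component of $Z(t)$ is bounded in $L^1(\Omega_{\lambda,L},\mu)$. The second is bounded by conservation of energy. This proves $\int f_\infty dy=\sigma$.

If $\nu_s=0$, then $F=\nabla\phi_\infty$ and $\|f_\infty\|_{L^1}=\|g(t)\|_{L^1}$, so the convergence in $L^1_{\rm loc}$ improves to \eqref{scatter}. Conversely, \eqref{scatter} for any profile forces the momentum distributions to converge in $L^1$, and then $\nu_s=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $f$ be such a solution, and take $F=\nabla\phi_\infty$. The functions $g(t)$ are non-negative and have the same mass as their distributional limit, so they converge against bounded continuous functions. Hence $\nu=\varrho_\infty\,dp$ in Theorem \ref{thm:3p}. That theorem shows that \eqref{cook} holds and that $g(t)$ converges in $L^1$, necessarily to $f_\infty$. By Theorem \ref{thm:2p}, $f$ is determined on $[T_0,\infty)$, and by Theorem \ref{thm:classical} it is then determined on $\R$.
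\end{proof}

\end{document}
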